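\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ug}{\underline{\mathfrak{g}}}
\newcommand{\uu}{\underline{u}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Dirichlet problem without symmetry]{Regularity of fully non-linear elliptic equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

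\begin{abstract}
We study the Dirichlet problem for concave elliptic equations that have no invariance property. A subsolution yields a smooth solution for every such equation if and only if the boundary has no saddle point. For hyperbolic polynomials of constant rank, among them the mixed Hessian operators, no condition on the boundary is needed.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded domain with smooth boundary, and let $\cS$ be the space of real symmetric $n\times n$ matrices. Let $\Gamma\subset\cS$ be a non-empty open convex set such that $A+B\in\Gamma$ whenever $A\in\Gamma$ and $B\geq0$.

We are concerned with the Dirichlet problem
\begin{equation}\label{main}
F(\g[u])=\psi \ \text{ in }\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega .
\end{equation}
Here $F\in C^\infty(\Gamma)$ and $\g[u]=\chi+D^2u$. The matrix field $\chi$ and the functions $\psi,\varphi$ are smooth up to the boundary. A function $u\in C^2(\bar\Omega)$ is \emph{admissible} if $\g[u]\in\Gamma$ on $\bar\Omega$. The hypotheses are ellipticity, concavity and non-degeneracy,
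\begin{gather}
DF>0\ \text{ in }\Gamma,\label{elliptic}\\
F\ \text{ is concave in }\Gamma,\label{concave}\\
\inf_\Omega\psi>\sup_{\partial\Gamma}F:=\sup_{A_0\in\partial\Gamma}\limsup_{A\to A_0}F(A),\label{nondeg}
\end{gather}
together with the existence of an admissible subsolution $\uu\in C^\infty(\bar\Omega)$:
\begin{equation}\label{sub}
F(\g[\uu])\geq\psi\ \text{ in }\bar\Omega,\qquad \uu=\varphi\ \text{ on }\partial\Omega .
\end{equation}
The last condition is clearly necessary for the existence of a smooth admissible solution.

When $F$ is a symmetric function of the eigenvalues, it is also sufficient. This theory began with Caffarelli-Nirenberg-Spruck \cite{CNS} and was extended by Trudinger \cite{Tr}. Conditions on the shape of the boundary were replaced by subsolutions in the work of Guan-Spruck \cite{GS}, and the result under \eqref{elliptic}--\eqref{sub} alone is due to Guan \cite{Guan}. For functions of the eigenvalues of the complex Hessian we refer to Li \cite{Li}, Collins-Picard \cite{CP} and Yuan \cite{Y3,Y22}. These works depend on the invariance of $F$. To bound the tangential-normal derivatives one differentiates the equation along a vector field tangent to $\partial\Omega$, and invariance is what controls the resulting commutator, which contains all of $D^2u$.

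Many natural operators have no such invariance. Mixed discriminants are an example, and so are most hyperbolic polynomials in the sense of G\aa rding \cite{Ga}. On uniformly convex domains one can appeal to Krylov's theory of degenerate Bellman equations \cite{Kr89,Kr95}. On the larger class of strictly $\Gamma$-convex domains, Harvey-Lawson \cite{HL09,HL19} obtained continuous solutions for hyperbolic polynomials without any invariance. For a recent regularity theory in their language of subequations, see Pidaparthy-Rubinstein \cite{PiRu}. To our knowledge it has remained open whether \eqref{elliptic}--\eqref{sub} imply smooth solvability for general $F$, and whether the solutions of Harvey-Lawson are smooth up to the boundary when the data are smooth and non-degenerate.

In this paper we answer both questions. We start from Yuan's quantitative boundary estimate \cite{Y3}, which has two ingredients. First, a barrier going back to \cite{CNS} keeps the tangential block of $\g[u]$ strictly inside the projected cone. Second, given this gap, a lemma on bordered matrices bounds the double normal entry by the \emph{square} of the tangential-normal entries. Our observation is that neither ingredient needs a bound for the tangential-normal entries, and that together they produce one. The quadratic growth is exactly what is needed to build lower barriers in boxes of width $\sqrt t$ and height $t$. These force the normal derivative to have small oscillation, and small oscillation can then take the place of invariance.

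Call $x\in\partial\Omega$ a \emph{saddle point} if $\partial\Omega$ has both a positive and a negative principal curvature at $x$.

\begin{theorem}\label{thm-domain}
For a bounded smooth domain $\Omega\subset\R^n$ the following are equivalent.
\begin{itemize}
\item[(a)] $\partial\Omega$ has no saddle point.
\item[(b)] For all $F,\Gamma,\chi,\psi,\varphi$ satisfying \eqref{elliptic}--\eqref{sub}, problem \eqref{main} has a unique admissible solution $u\in C^\infty(\bar\Omega)$.
\end{itemize}
\end{theorem}

Thus (b) holds for every smooth plane domain. In any dimension it holds for convex domains, not necessarily uniformly convex, and for convex domains with convex holes.

Saddle points can be allowed if more is known about $F$. A homogeneous polynomial $P$ of degree $m$ on $\cS$ with $P(I)>0$ is \emph{hyperbolic} if
\[
P(A+tI)=P(I)\prod_{i=1}^m\big(t+\lambda_i(A)\big),\qquad \lambda_1(A)\leq\dots\leq\lambda_m(A)\ \text{ real},
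\]
for all $A\in\cS$. It is a \emph{G\aa rding-Dirichlet polynomial} if its cone $\Gamma=\{\lambda_1>0\}$ contains the positive definite matrices. For a unit vector $\nu$ put
\[
\rk(\nu)=\deg_t P(I+t\,\nu\otimes\nu),\qquad Z_P=\{\nu:\ \rk(\nu)<\max\rk\}.
\]
The set $Z_P$ is a proper algebraic subset of the sphere. We call $P$ \emph{elliptic} if $\rk(\nu)\geq1$ for all $\nu$.

\begin{theorem}\label{thm-poly}
Let $P$ be an elliptic G\aa rding-Dirichlet polynomial and $F=\log P$. Suppose that no saddle point of $\partial\Omega$ has its normal in $Z_P$. If \eqref{sub} holds, then \eqref{main} has a unique admissible solution $u\in C^\infty(\bar\Omega)$. In particular, if $\rk$ is constant, this is true in every bounded smooth domain.
\end{theorem}

\begin{corollary}\label{cor-mixed}
Let $\Omega\subset\mathbb C^n$ be any bounded smooth domain, let $1\leq m\leq n$, and let $\omega_1,\dots,\omega_{n-m}$ be K\"ahler forms with constant coefficients. For a smooth real $(1,1)$-form $\chi$ and smooth $\psi,\varphi$, the problem
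\[
(\chi+\sqrt{-1}\partial\bar\partial u)^m\wedge\omega_1\wedge\dots\wedge\omega_{n-m}=e^\psi\,dV,\qquad u|_{\partial\Omega}=\varphi,
\]
has a unique smooth admissible solution as soon as it has a smooth admissible subsolution. The same is true in $\R^n$ for the mixed discriminant of $m$ copies of $\chi+D^2u$ with $n-m$ constant positive definite matrices.
\end{corollary}

The hypothesis on saddle points cannot be dropped, even for a quadratic polynomial. Write $\Delta'=\partial_1^2+\partial_2^2$. The operator $\Delta'u\cdot\Delta u$ is an elliptic G\aa rding-Dirichlet polynomial. Its cone is given by $\Delta'u>0$, $\Delta u>0$, and $Z_P=\{\nu_1=\nu_2=0\}$.

\begin{theorem}\label{thm-example}
Suppose that $\partial\Omega$ has a saddle point. In suitable affine coordinates centered at that point, and for all large $K$, the problem
\begin{equation}\label{example}
\Delta'u\cdot\Delta u=1\ \text{ in }\Omega,\qquad u=K|x|^4\ \text{ on }\partial\Omega
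\end{equation}
has a smooth admissible subsolution but no admissible solution in $C^2(\bar\Omega)$. For each $n\geq3$ this occurs on a real analytic domain $\Omega=\{\varrho>0\}$ with $-D^2\varrho\in\Gamma$ on $\bar\Omega$.
\end{theorem}

The last domain is strictly $\Gamma$-convex. So the continuous solution of Harvey-Lawson need not be $C^2$ up to the boundary, even when all data are real analytic.

\vspace{1.5mm}
In Section \ref{sec2} we reduce the existence statements to two propositions, which are proved in Sections \ref{sec3} and \ref{sec4}. Sections \ref{sec5} and \ref{sec6} contain the proofs of Theorems \ref{thm-poly} and \ref{thm-example}. Two algebraic lemmas are collected in Appendix \ref{app}.

\section{Sketch of proof}\label{sec2}

We write $A:B=\tr(AB)$ and $a\odot b=a\otimes b+b\otimes a$, and $|A|$ is the operator norm. Let $\sigma$ be the signed distance to $\partial\Omega$, positive in $\Omega$. Near $\partial\Omega$ it is smooth, and $\nu=D\sigma$ satisfies $D^2\sigma\,\nu=0$.

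Set $F=-\infty$ outside $\Gamma$. Then $F$ is non-decreasing on $\cS$. Looking at an interior extremum, we obtain the following form of the \emph{comparison principle}. Let $u$ solve \eqref{main}, let $U\subset\Omega$ be open, and let $w\in C^2(U)\cap C(\bar U)$. If $F(\g[w])>\psi$ in $U$ and $w\leq u$ on $\partial U$, then $w\leq u$ in $U$. The same holds with all three inequalities reversed.

For a unit vector $\nu$ and $s\in\R$, the substitute for the projected cone of \cite{CNS,Y3} is
\[
\Gamma_\infty(\nu,s)=\{A\in\cS:\ F(A+N\nu\otimes\nu)>s\ \text{ for some }N\}.
\]
It has the following properties.
\begin{itemize}
\item[(P1)] The set $\{(A,s):A\in\Gamma_\infty(\nu,s)\}$ is open and convex.
\item[(P2)] $\Gamma_\infty(\nu,s)$ is stable under adding a non-negative matrix, or a matrix $\nu\odot\xi$ with $\xi\in\R^n$.
\item[(P3)] If $F(A)\geq s$, then $A\in\Gamma_\infty(\nu,s)$.
\end{itemize}
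Indeed, (P1) follows from \eqref{concave}, (P2) from monotonicity, openness and Lemma \ref{lem-border}, and (P3) from \eqref{elliptic}. Put
\[
G(\nu,A,s)=\sup\{t:\ A-tI\in\Gamma_\infty(\nu,s)\}\in[-\infty,+\infty].
\]
Then $G>0$ if and only if $A\in\Gamma_\infty(\nu,s)$, and $G=0$ if $A\in\partial\Gamma_\infty(\nu,s)$.

\begin{definition}\label{def-reg}
A unit vector $\nu_0$ is a \emph{regular direction} of $F$ if, at every point $(\nu_0,A_0,s_0)$ where $G=0$, there is a smooth function $\Phi$ which vanishes at that point and satisfies $G\leq\Phi$ in a neighborhood of it in $\mathbb S^{n-1}\times\cS\times\R$.
\end{definition}

Our existence results are special cases of the next theorem.

\begin{theorem}\label{thm-general}
Assume \eqref{elliptic}--\eqref{sub}. If the normal at every saddle point of $\partial\Omega$ is a regular direction of $F$, then \eqref{main} has a unique admissible solution $u\in C^\infty(\bar\Omega)$.
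\end{theorem}

The estimates are proved by compactness, in the following setting. Assume \eqref{elliptic}--\eqref{sub} with the strict inequality $F(\ug)>\psi$ on $\bar\Omega$, where $\ug=\g[\uu]$. Let $\psi_j\to\psi$ in $C^\infty(\bar\Omega)$, and let $u_j\in C^\infty(\bar\Omega)$ be admissible solutions of \eqref{main} with right-hand sides $\psi_j$. Discarding finitely many $j$, we fix $\ve_0>0$ with
\begin{equation}\label{strict}
F(\ug-\ve_0I)\geq\psi_j+\ve_0\quad\text{on }\bar\Omega .
\end{equation}
Put
\[
v_j=u_j-\uu,\qquad Lw=DF(\g[u_j]):D^2w,\qquad \cF=1+\tr DF(\g[u_j]).
\]
Constants denoted by $C$ never depend on $j$. By concavity, at any point and for any $\ve>0$,
\begin{equation}\label{lin}
F(\ug+D^2w-\ve I)\geq\psi_j+\ve\quad\Longrightarrow\quad L(v_j-w)\leq-\ve\cF .
\end{equation}

\begin{lemma}\label{lem-basic}
There is a constant matrix $a>0$ such that, for every constant unit vector $e$,
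\begin{gather}
Lv_j\leq-\ve_0\cF,\qquad |L\partial_ev_j|\leq C\cF,\qquad a:D^2v_j\geq-C,\label{basic1}\\
0\leq v_j\leq C\sigma,\qquad |Dv_j|\leq C,\label{basic2}\\
\sup_\Omega|D^2v_j|\leq C\big(1+\sup_{\partial\Omega}|D^2v_j|\big).\label{basic3}
\end{gather}
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{strict} and \eqref{lin}. Differentiating the equation once gives the second. Differentiating it twice and using concavity gives $L\partial_e^2v_j\geq-C\cF$. Fix $A_0\in\Gamma$ and let $a=DF(A_0)$. Then $\psi_j\leq F(A_0)+a:(\g[u_j]-A_0)$, which is the third inequality.

By the maximum principle $0\leq v_j\leq h$, where $a:D^2h=-C$ and $h|_{\partial\Omega}=0$. Hence $v_j\leq C\sigma$, and $|Dv_j|\leq C$ on $\partial\Omega$. For large $C'$ the functions $\pm\partial_ev_j-C'v_j$ and $\partial_e^2v_j-C'v_j$ are subsolutions of $L$. This gives the gradient bound and the upper bound for $D^2v_j$ in \eqref{basic3}. The lower bound then follows from $a:D^2v_j\geq-C$.
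\end{proof}

Passing to a subsequence, we assume that $v_j\to v$ uniformly. For $x\in\partial\Omega$ define
\begin{align*}
\eta(x)&=\limsup_{t\to0^+}\frac{v(x+t\nu(x))}{t}\in[0,\infty),\\
\eta_*(x)&=\sup\big\{\theta\geq0:\ \ug(x)+\theta D^2\sigma(x)\in\Gamma_\infty(\nu(x),\psi(x))\big\}\in(0,\infty].
\end{align*}
By (P1) the set in braces is the interval $[0,\eta_*(x))$. The gap mentioned in the introduction is the inequality $\eta<\eta_*$.

\begin{proposition}\label{prop-gap}
Let $x_0\in\partial\Omega$. If $x_0$ is not a saddle point, or if $\nu(x_0)$ is a regular direction of $F$, then $\eta(x_0)<\eta_*(x_0)$.
\end{proposition}

\begin{proposition}\label{prop-est}
If $\eta<\eta_*$ at every point of $\partial\Omega$, then $\sup_{\partial\Omega}|D^2v_j|$ is bounded independently of $j$.
\end{proposition}

Proposition \ref{prop-est} needs no further hypothesis on $F$ or $\Omega$. Thus failure of the gap is the only obstruction to the estimate.

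\begin{proof}[Proof of Theorem \ref{thm-general}]
Since $\Gamma$ is convex, the difference of two admissible solutions solves a linear elliptic equation. This gives uniqueness.

Denote the given subsolution by $u^0$. Solve $DF(\g[u^0]):D^2h=1$ with $h|_{\partial\Omega}=0$. For small $\ve>0$ the function $\uu=u^0+\ve h$ satisfies $F(\g[\uu])>F(\g[u^0])$. It is therefore a strict subsolution for each of the right-hand sides
\[
\psi^t=(1-t)F(\g[u^0])+t\psi\geq\psi,\qquad 0\leq t\leq1.
\]
The set of $t$ for which there is a smooth admissible solution contains $0$, and it is open by the implicit function theorem.

Take a convergent sequence $t_j$ in this set. By Lemma \ref{lem-basic} and Propositions \ref{prop-gap} and \ref{prop-est}, a subsequence of the solutions $u_j$ is bounded in $C^2(\bar\Omega)$. By \eqref{nondeg} the matrices $\g[u_j]$ stay in a compact subset of $\Gamma$, so the equations are uniformly elliptic. The global Evans-Krylov estimate (\cite{Kr83}, \cite[Chapter 17]{GT}) and Schauder theory bound all derivatives. Hence the set is closed, and it contains $1$.
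\end{proof}

Theorem \ref{thm-domain} follows from Theorems \ref{thm-general} and \ref{thm-example}, because hypotheses \eqref{elliptic}--\eqref{sub} are preserved by affine changes of coordinates.

\section{Proof of Proposition \ref{prop-gap}}\label{sec3}

Choose coordinates with $x_0=0$ and $\nu(0)=e_n$, and put $\Omega_r=\Omega\cap B_r(0)$. We may assume that $\eta_*=\eta_*(0)$ is finite. Then
\[
A_*:=\ug(0)+\eta_*D^2\sigma(0)\in\partial\Gamma_\infty(e_n,\psi(0)).
\]

\begin{lemma}\label{lem-barrier}
Under either hypothesis of Proposition \ref{prop-gap}, there are $r>0$ and $w\in C^\infty(\bar\Omega_r)$ with $w(0)=0$ and $\partial_nw(0)=\eta_*$, such that
\[
F(\ug+D^2w)<\psi\ \text{ on }\bar\Omega_r,\qquad v_j\leq w\ \text{ on }\partial\Omega_r\ \text{ for all }j.
\]
\end{lemma}

\subsection{The barrier at a point which is not a saddle}
By (P1) there are $\mu\in\cS$ and $\beta\in\R$ such that
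\[
\mu:(A-A_*)-\beta(s-\psi(0))>0\quad\text{whenever }A\in\Gamma_\infty(e_n,s).
\]
By (P2), $\mu\geq0$ and $\mu e_n=0$. Let $S=-D^2\sigma(0)$. Taking $A=\ug(0)$ and $s=\psi(0)$ gives $k:=\mu:S>0$. Since $S$ is semi-definite, it follows that $S\geq0$. In view of (P3), the differential inequality in the lemma will follow from
\begin{equation}\label{mu-ineq}
E[w]:=\mu:(\ug+D^2w-A_*)-\beta(\psi-\psi(0))\leq0\quad\text{on }\bar\Omega_r .
\end{equation}
We take
\[
w=(\eta_*+l\cdot x)\sigma+K(\sigma d+\tau^2|x|^4),\qquad d=x_n+\tau|x|^2,
\]
and choose $l\in\R^n$, $\tau$, $r$, $K$ in this order. Note that
\[
\sigma=x_n-\tfrac12Sx\cdot x+O(|x|^3),\qquad D\sigma=e_n-Sx+O(|x|^2).
\]

The smooth function $E[\eta_*\sigma]$ vanishes at $0$, so it equals $b\cdot x+O(|x|^2)$ for some $b\in\R^n$. Since $\mu e_n=0$,
\[
\mu:D^2\big((l\cdot x)\sigma\big)=-(kl+2S\mu l)\cdot x+O(|x|^2).
\]
The eigenvalues of $S\mu$ are non-negative, so we may set $l=(kI+2S\mu)^{-1}b$. Then
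\begin{equation}\label{first-part}
E[(\eta_*+l\cdot x)\sigma]\leq C|x|^2 .
\end{equation}

Let $0<\tau<1$. If $r$ is small in terms of $\tau$, then on $\bar\Omega_r$
\[
d\geq\sigma+\tfrac12Sx\cdot x+\tfrac\tau2|x|^2,\qquad |\mu D\sigma|\leq C|Sx|+C|x|^2\leq C\sqrt d,
\]
with $C$ independent of $\tau$. Here we used $|Sx|^2\leq|S|\,Sx\cdot x$. Also $\tau|x|\leq\sqrt{2\tau d}$. Therefore
\begin{align*}
\mu:D^2(\sigma d+\tau^2|x|^4)
&\leq d\,\mu:D^2\sigma+4\tau\,\mu D\sigma\cdot x+2\tau\sigma\tr\mu+C\tau^2|x|^2\\
&\leq(-k+Cr+C\sqrt\tau)\,d\leq-\tfrac14k\tau|x|^2,
\end{align*}
once $\tau$ and then $r$ are fixed small enough. With \eqref{first-part}, this gives \eqref{mu-ineq} for large $K$.

Finally, $w\geq0=v_j$ on $\partial\Omega\cap\bar B_r$, and $w\geq K\tau^2r^4-C$ on $\bar\Omega\cap\partial B_r$. So $w\geq v_j$ on $\partial\Omega_r$ for large $K$.

\subsection{The barrier in a regular direction}
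Here we use the function of \cite{CNS}, in the form given in \cite[Section 3.2]{Y3}:
\[
w=(\eta_*+l\cdot x)\sigma+Kd^2,\qquad d=\sigma+\tau|x|^2 .
\]
Let $\Phi$ be given by Definition \ref{def-reg} at $(e_n,A_*,\psi(0))$. Let $\mu$ be its gradient with respect to $A$ at this point, and let $k=-\mu:D^2\sigma(0)$. By \eqref{strict}, $\ug(0)-\ve_0I\in\Gamma_\infty(e_n,\psi(0))$. Convexity then gives
\[
G\big(e_n,A_*-\theta D^2\sigma(0),\psi(0)\big)\geq\ve_0\theta/\eta_*\qquad(0<\theta\leq\eta_*).
\]
Hence $k\geq\ve_0/\eta_*>0$. Fix $\tau>0$ so small that $kI+4\tau\mu$ is invertible, $2\tau\tr\mu\leq k/2$ and $2\tau\eta_*\leq\ve_0$.

Put $\tilde\nu=Dd/|Dd|$ and $\Gamma_x=\Gamma_\infty(\tilde\nu(x),\psi(x))$, and define
\[
A(x,\theta)=\ug+(\eta_*+l\cdot x)D^2\sigma-2\tau\,l\odot x+\theta D^2d .
\]
Since $D\sigma=Dd-2\tau x$,
\begin{equation}\label{mod}
\ug+D^2w=A(x,2Kd)+Dd\odot(l+K\,Dd).
\end{equation}
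The function $\Phi(\tilde\nu(x),A(x,\theta),\psi(x))$ vanishes at $(x,\theta)=(0,0)$. Its linear part there is
\[
(b-kl-4\tau\mu l)\cdot x+(2\tau\tr\mu-k)\theta,
\]
where $b$ does not depend on $l$. Set $l=(kI+4\tau\mu)^{-1}b$. For small $|x|$ and small $\theta\geq0$ we obtain
\[
G(\tilde\nu(x),A(x,\theta),\psi(x))\leq-\tfrac k2\theta+C_0(|x|^2+\theta^2).
\]
Let $\theta_1(x)=4C_0|x|^2/k$. If $r$ is small, then $A(x,\theta_1(x))\notin\Gamma_x$ on $\bar\Omega_r$.

On the other hand, $A(0,-\eta_*)=\ug(0)-2\tau\eta_*I$. By \eqref{strict} and continuity, $A(x,-\eta_*)\in\Gamma_x$ on $\bar\Omega_r$ for small $r$. As $\Gamma_x$ is convex, we conclude that
\[
A(x,\theta)\notin\Gamma_x\qquad\text{for all }x\in\bar\Omega_r\text{ and all }\theta\geq\theta_1(x).
\]
For large $K$ we have $2Kd\geq\theta_1$. Then \eqref{mod}, (P2) and (P3) give $F(\ug+D^2w)<\psi$ on $\bar\Omega_r$. The inequality on $\partial\Omega_r$ is obtained as before. This proves Lemma \ref{lem-barrier}.

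\subsection{Completion of the proof}
Choose $s_0$ with $\sup_{\partial\Gamma}F<s_0<\inf\psi$. The set $\{(A,s):F(A)\geq s\geq s_0\}$ is closed in $\cS\times\R$. By Lemma \ref{lem-barrier} it is disjoint from the compact set of values of $(\ug+D^2w,\psi)$ on $\bar\Omega_r$. Hence there is $\ve>0$ such that
\[
\tilde w=w+\ve(|x|^2-r\sigma)
\]
satisfies $F(\ug+D^2\tilde w)<\psi_j$ in $\Omega_r$ for all large $j$. Since $\sigma\leq|x|$, we have $\tilde w\geq w\geq v_j$ on $\partial\Omega_r$. By comparison $v_j\leq\tilde w$, and so $v\leq\tilde w$ in $\Omega_r$. Thus $\eta(0)\leq\eta_*-\ve r$. \qed

\section{Proof of Proposition \ref{prop-est}}\label{sec4}

\subsection{Preliminaries}
Fix a boundary point. Again we take it as the origin, with $\nu(0)=e_n$, and we write $x=(x',x_n)$. The first lemma is the form in which we use Yuan's quadratic growth condition.

\begin{lemma}\label{lem-Q}
Let $0\leq\theta_0<\eta_*(0)$. There are $\delta,N>0$ such that, on $\bar\Omega_\delta$ and for all large $j$,
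\[
F\big(\ug+\theta D^2\sigma+B+\nu\odot\xi+R\,\nu\otimes\nu\big)\geq\psi_j+\delta
\]
whenever $|\theta-\theta_0|\leq\delta$, $|B|\leq\delta$ and $R\geq N(1+|\xi|^2)$.
\end{lemma}

\begin{proof}
By the definition of $\eta_*$ and continuity, there are $N_0\geq0$ and $\delta>0$ such that
\[
F(\ug+\theta D^2\sigma-2\delta I+N_0\nu\otimes\nu)\geq\psi_j+\delta
\]
on $\bar\Omega_\delta$, for $|\theta-\theta_0|\leq\delta$ and large $j$. Apply Lemma \ref{lem-border} with $\ve=\delta$, and take $N=\max\{N_0,1/\delta\}$.
\end{proof}

Translation invariance alone gives a tangential estimate at the matching scale.

\begin{lemma}\label{lem-tan}
There is $C_1>0$ such that, for $x\in\bar\Omega$ near $0$,
\begin{equation}\label{tan}
|v_j(x)-v_j(\sigma(x)e_n)|\leq C_1\sqrt{\sigma(x)}\,|x'| .
\end{equation}
\end{lemma}

\begin{proof}
Let $y\in\partial\Omega$, let $e\perp\nu(y)$ be a unit vector, and let $t>0$ be small. On $\partial\Omega$ the gradient of $v_j$ is normal and bounded, so there
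\[
|\partial_ev_j|\leq C|x-y|\leq C\big(\sqrt t+|x-y|^2/\sqrt t\big).
\]
The function $h=|x-y|^2+3v_j/\ve_0$ satisfies $Lh\leq-\cF$. By \eqref{basic1} and the maximum principle, $|\partial_ev_j|\leq C(\sqrt t+h/\sqrt t)$ in $\Omega$. At $y+t\nu(y)$ we have $h\leq Ct$, and therefore $|\partial_ev_j|\leq C\sqrt t$.

So the gradient of $v_j$ along the level set $\{\sigma=t\}$ is at most $C\sqrt t$. A point $x$ of this level set near $0$ can be joined to $te_n$, within the level set, by a curve of length at most $C|x'|$. This gives \eqref{tan}.
\end{proof}

\subsection{First ingredient of proof}
We show that $v_j/\sigma$ has small oscillation near the origin. The argument is in the spirit of Krylov's boundary estimate for this quotient \cite{Kr83}, with Lemma \ref{lem-Q} in place of uniform ellipticity.

\begin{lemma}\label{lem-cont}
If $\eta(0)<\eta_*(0)$, then $v_j(x)/\sigma(x)\to\eta(0)$ as $j\to\infty$ and $x\to0$ in $\Omega$, independently of each other.
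\end{lemma}

\begin{proof}
\emph{Upper bound.} Let $\ve>0$ and $z=v_j-\eta(0)\sigma$. By \eqref{tan} and the definition of $\eta$, for each small $t$ we have $z\leq\ve t$ on $\bar\Omega_t$ for all large $j$. Moreover $z=0$ on $\partial\Omega$ and $a:D^2z\geq-C$.

For $y\in\partial\Omega\cap B_{t/2}$ let
\[
h=|x-y|^2+K(2t\sigma-\sigma^2).
\]
If $K$ is a large fixed constant and $t$ is small, then $a:D^2h\leq-1$ and $h\geq|x-y|^2$ in $\Omega_t$. The maximum principle gives $z\leq(4\ve/t+C)h$ in $\Omega_t$. For $x\in\Omega_{t/4}$ take $y$ to be the nearest boundary point. Then $h(x)\leq(2K+1)t\sigma(x)$, so $z\leq C(\ve+t)\sigma$ in $\Omega_{t/4}$. Thus $\limsup v_j/\sigma\leq\eta(0)$.

\emph{Lower bound.} Let
\[
\theta_0=\liminf_{j\to\infty,\ x\to0}v_j(x)/\sigma(x)\geq0,
\]
and suppose that $4\gamma:=\eta(0)-\theta_0>0$. Since $\theta_0<\eta_*(0)$, Lemma \ref{lem-Q} provides $\delta$ and $N$. Put $c=\gamma/C_1$ and fix $\kappa>0$ with
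\begin{equation}\label{kappa}
\kappa\leq\gamma,\qquad 3\kappa\leq\delta,\qquad 6\kappa\leq c^2\delta,\qquad 36N\kappa\leq c^2 .
\end{equation}
Near the origin consider the boxes
\[
Q_t=\{|x'|<c\sqrt t,\ 0<\sigma<t\}.
\]
There are arbitrarily small $t$ with $v(te_n)>(\theta_0+3\gamma)t$. Fix one so small that $t\leq\kappa/N$, that $Q_t\subset\Omega_\delta$, and that
\begin{equation}\label{side}
v_j\geq(\theta_0-\kappa)\sigma\quad\text{on }\bar Q_t\text{ for all large }j .
\end{equation}
By \eqref{tan} and the choice of $c$, for large $j$ we also have
\begin{equation}\label{top}
v_j\geq(\theta_0+2\gamma)t\quad\text{on }\bar Q_t\cap\{\sigma=t\}.
\end{equation}

Define
\[
w=q\sigma+\frac{\kappa}{t}\sigma^2,\qquad q=\theta_0+\kappa\Big(1-\frac{3|x'|^2}{c^2t}\Big).
\]
On the bottom of $Q_t$ we have $w=0$. On the side $w\leq(\theta_0-\kappa)\sigma$, and on the top $w\leq(\theta_0+2\kappa)t$. So $w\leq v_j$ on $\partial Q_t$, by \eqref{side} and \eqref{top}. Next,
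\[
D^2w=\Big(q+\frac{2\kappa\sigma}{t}\Big)D^2\sigma+\sigma D^2q+\nu\odot Dq+\frac{2\kappa}{t}\,\nu\otimes\nu .
\]
By \eqref{kappa} we have in $Q_t$
\begin{gather*}
\Big|q+\frac{2\kappa\sigma}t-\theta_0\Big|\leq3\kappa\leq\delta,\qquad |\sigma D^2q|\leq\frac{6\kappa}{c^2}\leq\delta,\\
N(1+|Dq|^2)\leq N+\frac{36N\kappa^2}{c^2t}\leq\frac{2\kappa}t .
\end{gather*}
Lemma \ref{lem-Q} shows that $F(\ug+D^2w)>\psi_j$. By comparison, $v_j\geq w$ in $Q_t$ for all large $j$. But $w/\sigma\to\theta_0+\kappa$ as $x\to0$, which contradicts the definition of $\theta_0$.
\end{proof}

\subsection{Second ingredient of proof}
Let $\eta_j=\partial_\nu v_j$ on $\partial\Omega$, and let $\nabla\eta_j$ be its gradient along $\partial\Omega$. Differentiating $Dv_j=\eta_j\nu$ in tangential directions gives
\begin{equation}\label{hess}
D^2v_j=\eta_jD^2\sigma+\nu\odot\nabla\eta_j+R_j\,\nu\otimes\nu\quad\text{on }\partial\Omega,
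\end{equation}
where $R_j=D^2v_j(\nu,\nu)$.

\begin{lemma}\label{lem-mixed}
If $\eta<\eta_*$ on $\partial\Omega$, then $M_j=\max_{\partial\Omega}|\nabla\eta_j|$ is bounded.
\end{lemma}

\begin{proof}
Suppose that $M_j\to\infty$ along a subsequence. Choose $y_j\in\partial\Omega$ and a unit vector $e\perp\nu(y_j)$, depending on $j$, with $e\cdot\nabla\eta_j(y_j)=M_j$. We may assume that $y_j$ converges, and we take its limit as the origin. Let $\delta,N$ be given by Lemma \ref{lem-Q} for $\theta_0=\eta(0)$.

Let $0<\ve<\delta/2$. By Lemma \ref{lem-cont} there is $r\in(0,\min\{1,\delta,\ve/N\})$ such that $|v_j/\sigma-\theta_0|\leq\ve$ in $\Omega_r$ for all large $j$. Put
\[
h=v_j-w,\qquad w=(\theta_0-2\ve)\sigma+\frac N2\sigma^2-\frac\delta4|x-y_j|^2 .
\]
This is a barrier of the type used in \cite{GS,Guan}, but the coefficient of $\sigma$ is chosen so that its normal derivative is small. We have
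\[
D^2w-\frac\delta2I=(\theta_0-2\ve+N\sigma)D^2\sigma-\delta I+N\nu\otimes\nu .
\]
So Lemma \ref{lem-Q}, \eqref{lin} and the choice of $r$ give
\begin{equation}\label{h}
\begin{gathered}
Lh\leq-\frac\delta2\cF,\qquad h\geq\frac\delta4|x-y_j|^2\quad\text{on }\bar\Omega_r,\\
h(y_j)=0,\qquad \partial_\nu h(y_j)\leq3\ve .
\end{gathered}
\end{equation}

Now differentiate in the \emph{constant} direction $e$, and let
\[
z=\partial_ev_j-\eta_j(y_j)\,\partial_e\sigma .
\]
In what follows $C$ is independent of $\ve$ and $r$. By Lemma \ref{lem-basic}, $|z|\leq C$ and $|Lz|\leq C\cF$ in $\Omega_r$. On $\partial\Omega\cap\bar B_r$,
\[
|z|=|\eta_j-\eta_j(y_j)|\,|e\cdot\nu|\leq CM_j|x-y_j|^2 .
\]
On $\partial B_r$ we have $|x-y_j|\geq r/2$ for large $j$. By \eqref{h} and the maximum principle,
\[
|z|\leq C\delta^{-1}(M_j+r^{-2})\,h\quad\text{in }\Omega_r .
\]
Both sides vanish at $y_j$, and $\partial_\nu z(y_j)=M_j$ by \eqref{hess}. Hence
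\[
M_j\leq3C\ve\delta^{-1}(M_j+r^{-2}).
\]
Choose $\ve$ with $3C\ve\delta^{-1}\leq\frac12$. Then $M_j\leq r^{-2}$ for large $j$, a contradiction.
\end{proof}

\subsection{Completion of the proof}
By \eqref{hess} and Lemma \ref{lem-mixed}, it remains to bound $R_j$. The lower bound follows from $a:D^2v_j\geq-C$. Suppose that $R_j(y_j)\to+\infty$ along a subsequence. As before we may assume $y_j\to0$. By Lemma \ref{lem-cont}, $\eta_j(y_j)\to\eta(0)$. Since $F(\ug+D^2v_j)=\psi_j$, Lemma \ref{lem-Q} and \eqref{hess} force
\[
R_j(y_j)<N(1+M_j^2)
\]
for large $j$. This contradicts Lemma \ref{lem-mixed}. \qed

\section{Proof of Theorem \ref{thm-poly}}\label{sec5}

We use the following facts from G\aa rding's theory \cite{Ga,HL13}.
\begin{itemize}
\item The smallest eigenvalue $\lambda_1$ is concave, and $\log P$ is concave on $\Gamma$.
\item Each $\lambda_i$ is non-decreasing in the directions of $\bar\Gamma$.
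\item The derivative of $P$ in a direction of $\Gamma$ is hyperbolic, and its cone contains $\Gamma$.
\end{itemize}
Since $\bar\Gamma$ contains the non-negative matrices, the second fact gives
\begin{equation}\label{lip}
|\lambda_i(A+B)-\lambda_i(A)|\leq|B| .
\end{equation}

Let $E=\nu\otimes\nu$. Exactly $\rk(\nu)$ of the numbers $\lambda_i(E)$ are positive, and the others vanish. As $\rk(\nu)\geq1$, monotonicity and \eqref{lip} show that $P(A+NE)\to\infty$ as $N\to\infty$, for every $A\in\Gamma$. A concave function of $N$ which tends to $+\infty$ has positive derivative, so $F=\log P$ satisfies \eqref{elliptic}. Condition \eqref{nondeg} holds because $P=0$ on $\partial\Gamma$. We also see that $\Gamma_\infty(\nu,s)=\Gamma+\R E$ for every $s$, and hence
\[
G(\nu,A,s)=\lim_{N\to\infty}\lambda_1(A+NE).
\]
By Theorem \ref{thm-general}, it suffices to prove the next lemma.

\begin{lemma}
Every unit vector $\nu_0\notin Z_P$ is a regular direction of $F$.
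\end{lemma}

\begin{proof}
Near $\nu_0$ the rank has a constant value $p$. If $p=m$, then $G=+\infty$ and there is nothing to prove. Let $p<m$. For $i\leq m-p$, the number $\lambda_i(A+NE)$ is non-decreasing in $N$ and bounded by $|A|$, so it has a limit $\lambda_i^\infty(\nu,A)$. For $i>m-p$ we have $\lambda_i(A+NE)/N\to\lambda_i(E)>0$. Therefore
\[
\lim_{N\to\infty}N^{-p}P(A-tI+NE)=c(\nu)\prod_{i=1}^{m-p}\big(\lambda_i^\infty(\nu,A)-t\big),\qquad c(\nu)>0 .
\]
The left side, which is the localization of $P$ at $E$ in the sense of \cite{ABG}, is the coefficient of $N^p$ in $P(A-tI+NE)$. It is thus a polynomial in $(\nu,A,t)$. Dividing by its leading coefficient in $t$, we see that $G=\lambda_1^\infty$ is the smallest root of a monic polynomial with real roots and with coefficients smooth in $(\nu,A)$. Lemma \ref{lem-root} provides the function $\Phi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-mixed}]
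Up to a positive factor, the operator is obtained by differentiating the real or Hermitian determinant in $n-m$ positive definite directions. So it is a G\aa rding-Dirichlet polynomial. The matrix $\nu\otimes\nu$ has rank one, and in the complex case its Hermitian part has complex rank one. Hence $P(I+t\nu\otimes\nu)$ is affine in $t$. Its slope is a positive multiple of a mixed discriminant of positive definite matrices of size $n-1$. Thus $\rk\equiv1$.
\end{proof}

\begin{remark}
Suppose that $F$ is invariant under a closed subgroup of $O(n)$ acting transitively on the sphere. Then $G(\nu,A,s)=G(\nu_0,g(\nu)^TAg(\nu),s)$, where $g(\nu)$ is a smooth local choice of group elements with $g(\nu)\nu_0=\nu$. Since $G(\nu_0,\cdot,\cdot)$ is concave, every direction is regular. So Theorem \ref{thm-general} contains the known subsolution theorems for real and complex Hessian equations in Euclidean domains. We do not treat curved backgrounds, or forms $\omega_i$ with variable coefficients, because \eqref{basic1} and \eqref{basic3} rest on translation invariance.
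\end{remark}

\section{Proof of Theorem \ref{thm-example}}\label{sec6}

We construct a second, singular subsolution which closes the gap at the saddle point. The phenomenon is a non-linear relative of the loss of regularity at characteristic boundary points found by Kohn-Nirenberg \cite{KN}.

Let $\varrho$ be a smooth defining function, positive in $\Omega$. Write $\nabla'=(\partial_1,\partial_2)$, $p=\nabla'\varrho$ and $H=(\partial_\alpha\partial_\beta\varrho)_{\alpha,\beta\leq2}$. By rescaling two principal directions with curvatures of opposite signs, we can choose affine coordinates centered at the saddle point such that
\begin{equation}\label{normal}
D\varrho(0)=e_n,\qquad H(0)=\diag(-\tfrac{11}{10},1).
\end{equation}

\subsection{Two local subsolutions}
Let $w_1=-20\varrho+N\varrho^2$. Then $\Delta'w_1(0)=2$, and $\Delta w_1(0)\geq2$ if $N$ is large. So $\Delta'w_1>1$ and $\Delta w_1>1$ near $0$.

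Let
\[
w_2=3\varrho\sqrt R,\qquad R=\varrho+\tfrac14|p|^2 .
\]
In $\Omega$ we have $0<\varrho\leq R$, so $w_2$ is smooth and positive there, with bounded gradient. We compute
\[
\tfrac13\sqrt R\,\Delta'w_2=R\tr H+p\cdot\nabla'R+\frac\varrho2\Delta'R-\frac{\varrho}{4R}|\nabla'R|^2 .
\]
Here $\nabla'R=Tp$ with $T=I+\frac12H$. At the origin $T=\diag(\frac9{20},\frac32)$, and
\[
\tr H=-\tfrac1{10},\qquad T-\tfrac14T^2>\tfrac18I,\qquad \Delta'R=\tr H+\tfrac12\tr H^2=\tfrac{201}{200}.
\]
Hence, in $\Omega$ near $0$,
\[
\tfrac13\sqrt R\,\Delta'w_2\geq-\tfrac14R+\tfrac18|p|^2+\tfrac12\varrho=\tfrac14R .
\]
Since $D\varrho(0)=DR(0)=e_n$, we also have, in $\Omega$ near $0$,
\[
\tfrac13\sqrt R\,\Delta w_2=R\Delta\varrho+D\varrho\cdot DR+\frac\varrho2\Delta R-\frac\varrho{4R}|DR|^2\geq\frac12 .
\]
So $\Delta'w_2$ and $\Delta w_2$ are positive there, and their product is at least $\frac98$.

\subsection{Completion of the proof}
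Choose $r$ so that the inequalities above hold in $\Omega\cap B_{2r}$. Take $\zeta\in C_c^\infty(B_{2r})$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_r$, and put
\[
W_i=\zeta w_i+K|x|^4,\qquad i=1,2.
\]
Both $\Delta'(\zeta w_i)$ and $\Delta(\zeta w_i)$ are bounded below in $\Omega$, while $\Delta'|x|^4$ and $\Delta|x|^4$ are at least $8|x|^2$. For large $K$, therefore, $D^2W_i\in\Gamma$ and $\Delta'W_i\cdot\Delta W_i>1$ in $\Omega$. Also $W_i=K|x|^4$ on $\partial\Omega$. In particular, $W_1$ is a smooth admissible subsolution of \eqref{example}.

Suppose that $u\in C^2(\bar\Omega)$ is an admissible solution. By comparison $u\geq W_2\geq0$. As $u(0)=0$, this gives $\partial_nu(0)\geq0$. Since $u-K|x|^4$ vanishes on $\partial\Omega$,
\[
\Delta'u(0)=\partial_nu(0)\,\Delta'\varrho(0)=-\tfrac1{10}\partial_nu(0)\leq0 .
\]
This contradicts admissibility.

For the last assertion take $\Omega=\{\varrho>0\}$ with
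\[
\varrho=x_n-\tfrac{11}{20}x_1^2+\tfrac12x_2^2-|x|^4 .
\]
Then \eqref{normal} holds, and both $-\Delta'\varrho$ and $-\Delta\varrho$ are at least $\frac1{10}$. At a critical point of $\varrho$ we have $4|x|^2x_n=1$, $x_2(1-4|x|^2)=0$, and $x_i=0$ for $i\neq2,n$. If $x_2\neq0$, then $|x|=\frac12$ and $x_n=1$, which is impossible. So the only critical point is $4^{-1/3}e_n$, and $\varrho>0$ there. Hence $\Omega$ is a bounded connected domain with real analytic boundary. \qed

\appendix

\section{Key lemmas}\label{app}

\subsection{Bordered matrices}
The following elementary inequality is the one-sided part of Yuan's quantitative lemma \cite[Lemma A.2]{Y3}. It does not mention eigenvalues, so it applies to any elliptic operator.

\begin{lemma}\label{lem-border}
For $\nu,\xi\in\R^n$ and $\ve>0$,
\[
\nu\odot\xi\geq-\ve I-\ve^{-1}|\xi|^2\,\nu\otimes\nu .
\]
\end{lemma}

\begin{proof}
For $y\in\R^n$ we have $2|\nu\cdot y|\,|\xi\cdot y|\leq\ve|y|^2+\ve^{-1}|\xi|^2(\nu\cdot y)^2$.
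\end{proof}

\subsection{The smallest root of a hyperbolic family}
Recall Bronshtein's theorem \cite{Br,PaRa}: if a monic polynomial has only real roots and its coefficients are $C^\infty$ functions on an open subset of $\R^q$, then its ordered roots are locally Lipschitz.

\begin{lemma}\label{lem-root}
Let $p(y,t)$ be a monic polynomial in $t$ with only real roots, whose coefficients are smooth near $y=0\in\R^q$. Let $\lambda(y)$ be its smallest root. Then there are $b\in\R^q$ and $C$ such that
\[
\lambda(y)\leq\lambda(0)+b\cdot y+C|y|^2\quad\text{near }0.
\]
\end{lemma}

\begin{proof}
We may assume $\lambda(0)=0$. Let $k$ be the multiplicity of this root. For small $y$, the power sums of the $k$ roots near $0$ are given by contour integrals, and so are smooth in $y$. Replacing $p$ by the corresponding factor, we may assume that
\[
p(y,t)=t^k+\sum_{i=1}^ka_i(y)t^{k-i},\qquad a_i(0)=0 .
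\]
By Bronshtein's theorem all roots are $O(|y|)$, so $a_i(y)=O(|y|^i)$. By Taylor's formula, $r^{-i}a_i(ry)$ extends smoothly across $r=0$, where it is a homogeneous polynomial of degree $i$ in $y$.

Hence $\tilde p(r,y,t)=r^{-k}p(ry,rt)$ has smooth coefficients. Its roots are real for $r\neq0$, and by continuity also for $r=0$. By Bronshtein's theorem again, its smallest root $\tilde\lambda(r,y)$ is Lipschitz for small $|r|$ and $|y|\leq1$.

The polynomial $\tilde p(0,y,t)$ is homogeneous in $(y,t)$ and hyperbolic in the direction $t$. By G\aa rding's theorem $\tilde\lambda(0,\cdot)$ is concave. It vanishes at $0$, so $\tilde\lambda(0,y)\leq b\cdot y$ for some $b$. For $|y|=1$ and small $r>0$ we conclude that
\[
\lambda(ry)=r\tilde\lambda(r,y)\leq r\,b\cdot y+Cr^2 .\qedhere
\]
\end{proof}

\end{document}
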